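\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{exa}[thm]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\Id}{\mathrm{Id}}

\title[On Rank Two Matrix Completion]{On Frameworks on Two Lines and Rank Two Matrix Completion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a deterministic polynomial time algorithm, and a min-max formula, for the rank function of the generic rank two matrix completion matroid. This is also the \( (2,2) \)-bipartite rigidity matroid, and the algorithm decides generic infinitesimal rigidity for plane frameworks whose joints lie on two lines. Both results come from a structure theorem: every dependence among the entries of a generic matrix of rank two persists when the entries are replaced by square blocks.
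\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Let \( G \) be a bipartite graph with parts \( I \) and \( J \), and regard its edges as the known positions in a generic \( I\times J \) matrix of rank \( d \). The known entries are dot products \( x_i\cdot y_j \) of generic vectors in \( \R^d \). Their Jacobian matrix is a close relative of the rigidity matrix, and its row matroid tells us which other entries are determined up to finitely many choices (\cite{SC}, \cite{KTT}). This is the {\em rank \( d \) completion matroid}, which is also the \( (d,d) \)-bipartite rigidity matroid of Kalai, Nevo and Novik (\cite{KNN}). For \( d=1 \) it is the cycle matroid of \( G \). For \( d=2 \) it is the rigidity matroid of a plane bar and joint framework with \( I \) on one line and \( J \) on another.

One might expect the case \( d=2 \) to yield to Henneberg extensions, as generic plane rigidity does in Laman's Theorem (\cite{Laman}). That induction works because a new joint of degree three, placed generically, blocks any given nontrivial motion of its neighbours. Cruickshank (\cite{Cruickshank}) studied the spaces of motions that escape the corresponding argument for three dimensional 2-extensions. He showed that, apart from one special family, they consist of affine motions, and he suggested a link with affine rigidity (\cite{GGLT}). On two lines, affine motions already defeat the 1-extension, and the natural edge count is not sufficient for independence (Examples \ref{exa:Henneberg} and \ref{exa:Banana}). Thus the characteristic difficulties of three dimensional rigidity appear in the plane, and they leave us with the following problem. For background see \cite{Bernstein}, \cite{BDGGL} and the survey \cite{CJJT}.

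\begin{prob}
\label{prob:Main}
Find a good characterisation of the independent sets of the rank two completion matroid. Can independence be decided in deterministic polynomial time?
\end{prob}

Substituting random numbers gives a randomised algorithm. The strongest structural result so far is due to Bernstein (\cite{Bernstein}), who used tropical geometry to prove that \( G \) is independent if and only if its edges can be coloured red and blue so that no cycle is monochromatic and no cycle alternates in colour. Brakensiek, Dhar, Gao, Gopi and Larson (\cite{BDGGL}) extended this to all characteristics and applied it to tensor codes. A colouring certifies independence, but there are exponentially many to try. As far as we know, no efficiently checkable certificate for dependence has been available.

In this article we solve Problem \ref{prob:Main}. We prove that the rank function of the matroid can be computed in deterministic polynomial time (Theorem \ref{thm:Algorithm}). The same holds for the generic rank of a plane framework on two lines, whether or not its graph is bipartite (Corollary \ref{cor:TwoLines}). We also prove a min-max formula (Theorem \ref{thm:MinMax}). It says that \( G \) is independent if and only if, for every space \( U \) of affine dependencies among generic collinear points indexed by \( I \),
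\[ \sum_{j\in J}\dim\{\omega\in U:\omega \text{ is supported on the neighbours of } j\}\leq 2\dim U. \]
So in this setting affine dependencies account for all stresses. We do not treat generic three dimensional frameworks.

Our method is to show that the normalised rank of the Jacobian does not grow when the coordinates of the \( x_i \) and of the \( y_j \) are replaced by matrices acting on the two factors of a tensor product. This brings the problem within reach of an algorithm of Arvind, Chatterjee and Mukhopadhyay (\cite{ACM}), which we use as a black box. The closest earlier equality of this kind that we know is the theorem of Iwata and Murota on generic matrices partitioned into \( 2\times2 \) blocks (\cite{IM}). There each variable is confined to one block, whereas here a variable occurs once for every edge at its vertex.

\subsection{Structure of the paper}
Section \ref{sec:Patterns} sets up the completion matrix and relates it to frameworks and to affine dependencies. This material is elementary and essentially known.

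In Sections \ref{sec:Approx} and \ref{sec:Blocks} we lift an algebraic relation among the entries to a noncommutative power series, one degree at a time. Working order by order around a commutative point is in the spirit of Kapranov (\cite{Kapranov}), and the tree that we attach to a valuation reflects the tropical geometry behind Bernstein's theorem. The outcome is Theorem \ref{thm:Main}, on which everything else rests.

Section \ref{sec:Applications} contains the algorithm and the min-max formula, together with precise statements of the two results from the literature that they require.

\subsection{Notation}

\subsubsection{Matrices}
We write \( \Id_p \) for the \( p\times p \) identity matrix. Suppose that the entries of a matrix \( T \) are rational linear forms in two disjoint sets of variables \( \cX \) and \( \cY \). A {\em \( (p,q) \)-substitution} chooses a real \( p\times p \) matrix \( X \) for each \( x\in\cX \) and a real \( q\times q \) matrix \( Y \) for each \( y\in\cY \), and replaces
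\[ x\mapsto X\otimes\Id_q,\qquad y\mapsto\Id_p\otimes Y. \]
Each entry of \( T \) becomes a square block of size \( pq \). We denote the resulting matrix by \( T(X,Y) \).

\subsubsection{Graphs}
Graphs are finite and simple. In a bipartite graph \( G=(V,E) \) with \( V=I\sqcup J \), an edge written \( ij \) has \( i\in I \) and \( j\in J \). The neighbour set of \( j \) is \( \Gamma(j) \).

\subsubsection{Miscellaneous}
For a field \( K \), we write \( K\langle Z\rangle \) for the algebra of polynomials in a set \( Z \) of noncommuting variables. Scalars commute with everything. The homogeneous part of \( f \) of degree \( k \) is \( f_k \), and \( f\equiv_k g \) means that \( f-g \) has no terms of degree at most \( k \).

\section{Patterns and Frameworks}
\label{sec:Patterns}

\subsection{The Completion Matrix}
A {\em pattern} is a bipartite graph \( G=(I\sqcup J,E) \) together with a set \( V_0 \) of pairwise nonadjacent vertices. For matrix completion one takes \( V_0=\emptyset \). We allow other choices only for the sake of Corollary \ref{cor:TwoLines}.

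Let \( x_i=(x_{i1},x_{i2}) \) for \( i\in I \) and \( y_j=(y_{j1},y_{j2})^T \) for \( j\in J \). We set \( x_{i1}=0 \) if \( i\in V_0 \) and \( y_{j2}=0 \) if \( j\in V_0 \). All the other coordinates are independent variables. They form two sets \( \cX \) and \( \cY \), and we put \( K=\Q(\cX,\cY) \). For \( ij\in E \) let
\[ a_{ij}=x_{i1}y_{j1}+x_{i2}y_{j2}, \]
which is a non-zero element of \( K \).

The {\em completion matrix} \( A_G \) is the Jacobian of \( (a_e)_{e\in E} \) with respect to \( \cX\cup\cY \). Its row \( ij \) has \( y_{j\alpha} \) in column \( x_{i\alpha} \), has \( x_{i\alpha} \) in column \( y_{j\alpha} \), and is zero elsewhere. Let \( r(G) \) be its rank over \( K \). A set of edges is {\em independent} if its rows are linearly independent. As the characteristic is zero, this happens precisely when the corresponding \( a_e \) are algebraically independent over \( \Q \). A {\em base} is a maximal independent subset of \( E \).

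The special feature of rank two is a factorisation. For \( i\in I \) and \( j\in J \) put
\[ \lambda_i=x_{i2},\quad t_i=x_{i2}^{-1}x_{i1},\qquad \lambda_j=y_{j1},\quad t_j=-y_{j2}y_{j1}^{-1}. \]
Then
\begin{equation}
\label{eq:Factor}
a_{ij}=\lambda_i(t_i-t_j)\lambda_j.
\end{equation}
We have \( t_v=0 \) for \( v\in V_0 \). The other \( t_v \), together with all the \( \lambda_v \), are algebraically independent over \( \Q \).

\subsection{Frameworks on Two Lines}

\begin{lem}
\label{lem:TwoLines}
Place \( i\in I \) at \( (t_i,0) \) and \( j\in J \) at \( (0,t_j) \), where \( t_v=0 \) for \( v\in V_0 \) and the other \( t_v \) are algebraically independent real numbers. The rigidity matrix of this plane framework has rank \( r(G) \).
\end{lem}

\begin{proof}
Divide row \( ij \) of \( A_G \) by \( \lambda_i\lambda_j \) and multiply the columns of each vertex \( v \) by \( \lambda_v \). The row now reads \( (1,-t_j) \) at \( i \) and \( (t_i,1) \) at \( j \). In the rigidity matrix it reads \( (t_i,-t_j) \) at \( i \) and \( (-t_i,t_j) \) at \( j \). So the two matrices differ by non-zero column scalings, except that the columns missing from \( A_G \) at vertices of \( V_0 \) appear in the rigidity matrix as zero columns.
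\end{proof}

\subsection{Affine Dependencies}
\label{subsec:Affine}
In this subsection \( V_0=\emptyset \). By the scaling just used, we may compute \( r(G) \) with \( x_i=(t_i,1) \), where the \( t_i \), \( i\in I \), are fixed algebraically independent real numbers. Let
\[ \cD=\Big\{\omega\in\R^I:\sum_i\omega_i=\sum_i\omega_it_i=0\Big\} \]
be the space of their affine dependencies, and let \( \cD_j \) consist of those that are supported on \( \Gamma(j) \).

\begin{lem}
\label{lem:Stress}
Consider a \( (1,q) \)-substitution with \( x_i=(t_i,1) \). The left kernel of \( A_G(X,Y) \) is the kernel of the map
\[ \Phi(Y):\bigoplus_{j\in J}\cD_j\otimes\R^q\to(\cD\otimes\R^q)^2,\qquad
(\omega^j)_j\mapsto\Big(\sum_j(\Id\otimes Y_{j\alpha}^T)\,\omega^j\Big)_{\alpha=1,2}. \]
\end{lem}

\begin{proof}
An element of the left kernel assigns a vector \( \omega^j_i\in\R^q \) to each edge \( ij \). The columns of \( j \) require that \( \omega^j\in\cD_j\otimes\R^q \). The columns of \( i \) require that \( \sum_jY_{j\alpha}^T\omega^j_i=0 \) for \( \alpha=1,2 \).
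\end{proof}

When \( q=1 \) and \( U \) is a subspace of \( \cD \), this map sends \( \bigoplus_j(U\cap\cD_j) \) into \( U^2 \). Therefore
\begin{equation}
\label{eq:EasyBound}
|E|-r(G)\geq\sum_{j\in J}\dim(U\cap\cD_j)-2\dim U.
\end{equation}

\begin{exa}
\label{exa:Henneberg}
Place \( K_{3,2} \) generically on the two axes and add a bar between two of the three collinear joints. The framework consists of two triangles on a common bar and one further joint of degree two, and it is isostatic. The 1-extension that deletes the added bar and puts a third joint on the second axis produces \( K_{3,3} \). This is dependent, by (\ref{eq:EasyBound}) with \( U=\cD \). The reason is that, in the coordinates of \( A_G \), each motion of \( K_{3,2} \) gives \( x_i \) a velocity \( x_iM \) for some \( 2\times2 \) matrix \( M \). Such an affine motion extends to a new vertex \( y \) in any position, with velocity \( -My \).
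\end{exa}

\begin{exa}
\label{exa:Banana}
The following graph is well known (compare \cite{KNN}). Let \( I=\{1,\dots,5\} \). Let two vertices of \( J \) have neighbour set \( \{1,2,3\} \), let two have \( \{3,4,5\} \), and let one have \( \{1,2,4,5\} \). Every subgraph with at least two vertices in each part satisfies the necessary count \( |E'|\leq2|V'|-4 \). Now let \( U \) be spanned by the dependencies on \( \{1,2,3\} \) and \( \{3,4,5\} \). Some non-zero element of \( U \) vanishes at \( 3 \), so the right side of (\ref{eq:EasyBound}) is \( 5-4 \) and the graph is dependent.
\end{exa}

\section{Noncommutative Approximations}
\label{sec:Approx}

Throughout this section and the next we fix a pattern \( G \) and a base \( B\subset E \). Let \( F \) be the field of elements of \( K \) that are algebraic over \( \Q(a_b:b\in B) \). Thus \( a_e\in F \) for every \( e\in E \).

Let \( \Omega \) be the \( K \)-vector space with basis \( \{dx:x\in\cX\}\cup\{dy:y\in\cY\} \), and for \( \phi\in K \) let \( d\phi\in\Omega \) be the usual differential. A derivation \( D \) of \( K \), with values in \( K \) or in an extension field, induces a \( K \)-linear map on \( \Omega \) that sends \( d\phi \) to \( D\phi \).

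A {\em flex} is a derivation \( D:K\to K \) with \( Da_b=0 \) for all \( b\in B \). Equivalently, the velocities \( Dx \) and \( Dy \) form a vector in the kernel of \( A_G \). Differentiating a minimal polynomial shows that every flex vanishes on \( F \). By linear algebra, the subspace of \( \Omega \) annihilated by all flexes is
\[ \Omega_B=\operatorname{span}_K\{da_b:b\in B\}. \]

Now treat the symbols \( dx \) and \( dy \) as noncommuting variables. Let \( R=K\langle dx,dy\rangle \), whose part of degree \( k \) is \( \Omega^{\otimes k} \), and let \( \widehat R \) be the corresponding algebra of formal power series. Put \( \hat x=x+dx \) and \( \hat y=y+dy \), leaving the zero coordinates equal to zero. For \( ij\in E \) define
\[ \hat a_{ij}=\hat x_{i1}\hat y_{j1}+\hat x_{i2}\hat y_{j2},\qquad z_{ij}=\hat a_{ij}/a_{ij}-1. \]
So \( z_e\in R \) has no constant term and its linear part is \( da_e/a_e \). We write \( z_B \) for the family \( (z_b)_{b\in B} \).

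\begin{defn}
An {\em approximation of order \( k \)} to an edge \( e\in E \) is a polynomial \( f\in K\langle Z_b:b\in B\rangle \) of degree at most \( k \) such that \( z_e\equiv_k f(z_B) \).
\end{defn}

For instance, \( 0 \) is an approximation of order \( 0 \), and an approximation of order \( 1 \) expresses row \( e \) of \( A_G \) in terms of the rows in \( B \). It is not clear that approximations of higher order exist. We first show that when they do, their coefficients are unchanged by every flex.

\begin{prop}
\label{prop:Coefficients}
The coefficients of any approximation belong to \( F \).
\end{prop}

\begin{proof}
Let \( f \) be an approximation of order \( k \) to \( e \), and suppose that one of its coefficients \( c \) is not in \( F \). We will find a valuation at which \( c \) has a pole, and then show that no coefficient of \( f \) can have a pole there.

Extend \( \{a_b:b\in B\}\cup\{c\} \) to a transcendence basis of \( K \) over \( \Q \). Let \( L \) be the algebraic closure of the field generated by the members of this basis other than \( c \). By the Newton--Puiseux theorem we may regard \( K \) as a subfield of the Laurent series field \( L((\epsilon)) \), with \( c=\epsilon^{-N} \) for some \( N\geq1 \). Let \( \cO=L[[\epsilon]] \), so that \( c\notin\cO \).

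For \( b\in B \), the derivation \( a_b\,\partial/\partial a_b \) extends to \( L \). Let \( D_b \) be its extension to \( L((\epsilon)) \) that acts on each coefficient separately. Since \( D_b \) does not lower the order of a series,
\begin{equation}
\label{eq:LogDerivative}
D_b\phi/\phi\in\cO\quad\text{for every non-zero }\phi\in L((\epsilon)).
\end{equation}

Next we choose coordinates suited to \( \cO \). Consider the complete graph on the set \( \{t_v:v\in V\}\subset K \), and give the edge \( tt' \) the order of the series \( t-t' \) as its weight. Take a spanning tree of maximum total weight. Each edge on the tree path from \( t \) to \( t' \) has weight at least that of \( tt' \), as otherwise an exchange would give a heavier tree.

Orient the tree arbitrarily. Let \( (\phi_l)_{l\in\Lambda} \) be the family consisting of \( \phi_v=\lambda_v \) for \( v\in V \), and \( \phi_h=t-t' \) for each tree edge \( h=tt' \). This family is algebraically independent over \( \Q \), since the \( \phi_h \) are linearly independent linear forms in the non-zero \( t_v \).

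A power series with non-zero constant term is invertible, so in \( \widehat R \) we can define
\[ \hat\lambda_i=\hat x_{i2},\quad\hat t_i=\hat x_{i2}^{-1}\hat x_{i1},\qquad
\hat\lambda_j=\hat y_{j1},\quad\hat t_j=-\hat y_{j2}\hat y_{j1}^{-1}. \]
Note that \( \hat t_v=0 \) for \( v\in V_0 \). With the factors in this order, (\ref{eq:Factor}) remains valid:
\begin{equation}
\label{eq:FactorHat}
\hat a_{ij}=\hat\lambda_i(\hat t_i-\hat t_j)\hat\lambda_j.
\end{equation}
Put \( \hat\phi_v=\hat\lambda_v \) and \( \hat\phi_h=\hat t-\hat t' \), and let \( w_l=\hat\phi_l/\phi_l-1 \) for \( l\in\Lambda \). Then \( w_l \) has no constant term and, by the product rule, its linear part is \( d\phi_l/\phi_l \). These linear parts are linearly independent.

For \( ij\in E \), write \( \hat t_i-\hat t_j \) as a signed sum of the \( \hat\phi_h \) along the tree path. Equation (\ref{eq:FactorHat}) becomes
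\[ 1+z_{ij}=(1+w_i)\Big(1+\sum_h\pm\frac{\phi_h}{t_i-t_j}\,w_h\Big)(1+w_j). \]
By the choice of the tree, all the quotients here lie in \( \cO \). So for each edge \( e'\in E \) we have \( z_{e'}=P^{e'}(w) \), where \( P^{e'}\in K\langle W_l:l\in\Lambda\rangle \) has no constant term and has its coefficients in \( \cO \).

Let \( C \) be the \( B\times\Lambda \) matrix for which the linear part of \( P^b \) is \( (CW)_b \). Comparing linear parts in \( z_b=P^b(w) \) gives
\[ \frac{da_b}{a_b}=\sum_{l\in\Lambda}C_{bl}\frac{d\phi_l}{\phi_l}. \]
Apply \( D_{b'} \) to this equation, for each \( b'\in B \). We obtain \( CC'=\Id \), where \( C'_{lb'}=D_{b'}\phi_l/\phi_l \). By (\ref{eq:LogDerivative}), the entries of \( C' \) lie in \( \cO \).

Because the linear parts of the \( w_l \) are independent, the substitution \( W\mapsto w \) preserves the lowest degree that occurs in a polynomial. Hence \( P^e\equiv_k f(P^B) \) in \( K\langle W\rangle \), where \( P^B=(P^b)_{b\in B} \). In particular \( f_0=0 \). For \( 1\leq m\leq k \), the terms of degree \( m \) give
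\[ f_m(CW)=\Big(P^e-\sum_{m'<m}f_{m'}(P^B)\Big)_m. \]
If \( f_0,\dots,f_{m-1} \) have coefficients in \( \cO \), then so does the right side. Substituting \( W=C'Z \) shows that \( f_m(Z) \) does too. By induction every coefficient of \( f \) lies in \( \cO \), which contradicts \( c\notin\cO \).
\end{proof}

\section{Replacing Entries by Blocks}
\label{sec:Blocks}

We can now state the structure theorem.

\begin{thm}
\label{thm:Main}
For every pattern \( G \) and every \( (p,q) \)-substitution,
\[ \operatorname{rank}A_G(X,Y)\leq pq\,r(G). \]
\end{thm}

Generic multiples of the identity give equality. The proof occupies the rest of this section. We will show that every edge has approximations of all orders, and then evaluate the resulting power series on matrices. To improve an approximation, we must show that the leading term of its error is a tensor annihilated by every flex in every position. Proposition \ref{prop:Coefficients} implies that the sum over the positions vanishes (Lemma \ref{lem:Sum}). The bipartite structure prevents cancellation between different positions (Lemma \ref{lem:Separate}).

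Fix an edge \( e \), an approximation \( f \) of order \( k\geq0 \) to \( e \), and a flex \( D \). Let
\[ g=z_e-f(z_B),\qquad\rho=g_{k+1}\in\Omega^{\otimes(k+1)}. \]
So \( g \) has no terms of degree at most \( k \). Let \( \iota \) be the \( K \)-linear derivation of \( R \) with \( \iota(dx)=Dx \) and \( \iota(dy)=Dy \). It lowers degrees by one.

\begin{lem}
\label{lem:Sum}
\( \iota(\rho)=0 \).
\end{lem}

\begin{proof}
Let \( \widetilde D \) be the derivation of \( R \) that applies \( D \) to the coefficient of each word in the \( dx \) and \( dy \). Put \( \nabla=\widetilde D-\iota \). Then \( \nabla\hat x=Dx-Dx=0 \), and likewise \( \nabla\hat y=0 \). Also \( \nabla \) vanishes on \( F \).

All the \( a_{ij} \) lie in \( F \), and by Proposition \ref{prop:Coefficients} so do the coefficients of \( f \). Thus \( g \) belongs to the ring generated by \( F \), the \( \hat x \) and the \( \hat y \), and so \( \nabla g=0 \). The part of \( \nabla g \) of degree \( k \) is \( \widetilde D(g_k)-\iota(g_{k+1})=-\iota(\rho) \).
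\end{proof}

To keep track of positions we use \( R\otimes_KR \), graded by total degree, with the bimodule structure
\[ r(u\otimes v)r'=ru\otimes vr'. \]
As \( R \) is free, any choice of values on the \( dx \) and \( dy \) extends uniquely to a \( K \)-linear map \( \delta:R\to R\otimes_KR \) with \( \delta(rr')=\delta(r)r'+r\delta(r') \). Such a map is called a {\em double derivation}. Let \( \delta_0 \) be the one given by
\[ \delta_0(dx)=Dx\,(1\otimes1),\qquad\delta_0(dy)=Dy\,(1\otimes1). \]
For \( 0\leq m\leq k \), the component of \( \delta_0(\rho) \) in \( \Omega^{\otimes m}\otimes\Omega^{\otimes(k-m)} \) is obtained by applying \( D \) to position \( m+1 \) of \( \rho \). The multiplication map \( R\otimes_KR\to R \) sends \( \delta_0(\rho) \) to \( \iota(\rho) \).

\begin{lem}
\label{lem:Separate}
\( \delta_0(\rho)=0 \).
\end{lem}

\begin{proof}
Let
\[ S=K\langle dx:x\in\cX\rangle\otimes_KK\langle dy:y\in\cY\rangle\subset R\otimes_KR. \]
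A word in the \( dx \) followed by a word in the \( dy \) determines both words. So multiplication is injective on \( S \), and by Lemma \ref{lem:Sum} it suffices to prove that \( \delta_0(\rho)\in S \).

The space \( S \) is closed under left multiplication by each \( dx \) and right multiplication by each \( dy \). Hence, if a double derivation \( \delta \) sends all the \( dx \) and \( dy \) into \( S \), then
\begin{equation}
\label{eq:InS}
\delta(\hat a_{ij})=\sum_{\alpha=1,2}\big(\delta(dx_{i\alpha})\,\hat y_{j\alpha}+\hat x_{i\alpha}\,\delta(dy_{j\alpha})\big)\in S
\end{equation}
for every edge \( ij \).

We construct such a \( \delta=\delta_0+\delta_1+\dots+\delta_k \), where \( \delta_m \) sends the \( dx \) and \( dy \) to elements of \( S \) of degree \( m \), so that \( \delta(\hat a_b)\equiv_k0 \) for all \( b\in B \). In degree \( 0 \) this holds because \( D \) is a flex. In degree \( m\geq1 \) it requires that, for \( ij\in B \),
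\begin{multline*}
\sum_\alpha\big(y_{j\alpha}\,\delta_m(dx_{i\alpha})+x_{i\alpha}\,\delta_m(dy_{j\alpha})\big)\\
=-\sum_\alpha\big(\delta_{m-1}(dx_{i\alpha})\,dy_{j\alpha}+dx_{i\alpha}\,\delta_{m-1}(dy_{j\alpha})\big).
\end{multline*}
Given \( \delta_{m-1} \), the right sides are elements of \( S \) of degree \( m \). The coefficient matrix on the left consists of the rows of \( A_G \) indexed by \( B \), so it has a right inverse over \( K \). Therefore a suitable \( \delta_m \) exists.

Now \( \delta(f(z_B)) \) is a sum of terms \( r\,\delta(z_b)\,r' \), so it has no terms of degree at most \( k \). It follows that \( \delta(g) \) and \( \delta(z_e) \) have the same part of degree \( k \), and by (\ref{eq:InS}) this part lies in \( S \). On the other hand, \( \delta_m \) changes degrees by \( m-1 \), and \( g \) has no terms of degree at most \( k \). So the part of \( \delta(g) \) of degree \( k \) is \( \delta_0(\rho) \).
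\end{proof}

\begin{prop}
\label{prop:Series}
For each \( e\in E \) there is a noncommutative formal power series \( f \), with coefficients in \( F \), such that \( z_e=f(z_B) \) in \( \widehat R \).
\end{prop}

\begin{proof}
Let \( f \) be an approximation of order \( k \), and define \( \rho \) as above. Lemma \ref{lem:Separate} holds for every flex, so
\[ \rho\in\bigcap_{m=0}^k\Omega^{\otimes m}\otimes\Omega_B\otimes\Omega^{\otimes(k-m)}=\Omega_B^{\otimes(k+1)}. \]
Thus \( \rho=f_{k+1}\big((da_b/a_b)_{b\in B}\big) \) for some homogeneous \( f_{k+1}\in K\langle Z\rangle \) of degree \( k+1 \). Since \( da_b/a_b \) is the linear part of \( z_b \), the polynomial \( f+f_{k+1} \) is an approximation of order \( k+1 \). Starting from \( f=0 \) and repeating this step produces the series. Its coefficients lie in \( F \) by Proposition \ref{prop:Coefficients}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
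First suppose that \( p=q \). Consider the polynomial map
\[ \Psi:(X,Y)\mapsto(X_{i1}Y_{j1}+X_{i2}Y_{j2})_{ij\in E}, \]
whose argument consists of a \( p\times p \) matrix for each variable in \( \cX\cup\cY \). Its differential sends \( (\dot X,\dot Y) \) to the family of matrices \( \sum_\alpha(\dot X_{i\alpha}Y_{j\alpha}+X_{i\alpha}\dot Y_{j\alpha}) \). If we list the entries of a matrix row by row, then left multiplication by \( X \) is \( X\otimes\Id_p \) and right multiplication by \( Y \) is \( \Id_p\otimes Y^T \). So the Jacobian of \( \Psi \) is \( A_G(X,Y^T) \).

In the identities of Proposition \ref{prop:Series}, replace each \( dx \) and \( dy \) by a \( p\times p \) matrix of new commuting variables, and call the set of all these variables \( \theta \). We obtain identities between matrices over \( K[[\theta]] \). They express every coordinate of \( \Psi(\hat x,\hat y) \) as a formal power series in the \( p^2|B| \) entries of the matrices \( z_b \).

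By the chain rule, the Jacobian of \( \Psi \) at \( (\hat x,\hat y) \) has rank at most \( p^2|B| \) over the fraction field of \( K[[\theta]] \). The entries of the matrices \( \hat x \) and \( \hat y \) are algebraically independent over \( \Q \). Hence all larger minors of the Jacobian vanish as polynomials. As \( |B|=r(G) \), this proves the theorem for \( p=q \).

For general \( p \) and \( q \), apply this case to the \( (pq,pq) \)-substitution given by the matrices \( X\otimes\Id_q \) and \( Y\otimes\Id_p \). Up to permutations of rows and columns, the resulting matrix is a direct sum of \( pq \) copies of \( A_G(X,Y) \). Thus \( pq\operatorname{rank}A_G(X,Y)\leq(pq)^2r(G) \).
\end{proof}

\section{Applications to Rigidity and Matrix Completion}
\label{sec:Applications}

Our algorithm relies on the following result.

\begin{thm}[Arvind, Chatterjee and Mukhopadhyay \cite{ACM}]
\label{thm:ACM}
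There is a deterministic polynomial time algorithm which, given a square matrix \( T \) whose entries are rational linear forms in two disjoint sets of variables \( \cX \) and \( \cY \), decides whether there are \( p,q\geq1 \) and a \( (p,q) \)-substitution for which \( T(X,Y) \) is invertible.
\end{thm}

In \cite{ACM} any fixed number of sets of variables is allowed, and the condition is phrased as invertibility over the universal skew field of fractions of \( \Q\langle\cX\rangle\otimes\Q\langle\cY\rangle \). Its equivalence with the condition above comes from the construction of that skew field by Klep, Vinnikov and Vol\v ci\v c (\cite{KVV}).

\begin{thm}
\label{thm:Algorithm}
The rank \( r(G) \) of a pattern, and a base of its edge set, can be computed in deterministic polynomial time.
\end{thm}

\begin{proof}
By the greedy algorithm for matroids, it is enough to decide whether the edge set of a pattern is independent. If \( A_G \) has more rows than columns then it is not. Otherwise add rows to \( A_G \) to obtain a square matrix \( T \), using a different new variable for each new entry. Put the new variables in \( \cX \).

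If \( E \) is independent then some \( (1,1) \)-substitution makes the rows of \( A_G \) independent, and we can choose the new entries so that \( T \) is invertible. Conversely, suppose that some \( (p,q) \)-substitution makes \( T \) invertible. Then \( A_G(X,Y) \) has rank \( pq|E| \), and Theorem \ref{thm:Main} gives \( r(G)=|E| \). So the algorithm of Theorem \ref{thm:ACM}, applied to \( T \), decides independence.
\end{proof}

\begin{cor}
Each of the following can be decided in deterministic polynomial time.
\begin{enumerate}
\item Whether a given set of entries of a generic rank two matrix determines a given further entry, or the whole matrix, up to finitely many possibilities.
\item Whether the edges of a given bipartite graph can be coloured red and blue with no monochromatic cycle and no alternating cycle.
\end{enumerate}
\end{cor}

\begin{proof}
An entry \( e \) is finitely determined by the entries in \( E \) precisely when \( r(G+e)=r(G) \). This gives (1). By Bernstein's theorem (\cite{Bernstein}), the colouring in (2) exists precisely when \( r(G)=|E| \).
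\end{proof}

By \cite{BDGGL}, the same test recognises the correctable erasure patterns of a maximally recoverable tensor code with two parity checks on each row and column. For frameworks we obtain the following.

\begin{cor}
\label{cor:TwoLines}
Let \( H \) be any graph, and assign each of its vertices to one of two distinct lines in the plane. The maximum rank of the rigidity matrix, over all placements that respect the assignment, can be computed in deterministic polynomial time. In particular, we can decide in that time whether almost all such frameworks are infinitesimally rigid.
\end{cor}

\begin{proof}
The rank of the rigidity matrix is projectively invariant (see \cite{EJNSTW}), so we may take the lines to be the axes. Let \( I \) and \( J \) be the two classes of vertices. Subdivide each edge \( uv \) that lies inside a class by a new vertex \( w \). Put \( w \) in the other class and in \( V_0 \), and place it at the origin. This produces a pattern \( G \).

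The bars \( uw \) and \( wv \) are collinear. Equilibrium at \( w \) says that they exert opposite forces on \( u \) and \( v \) along their line, and these are exactly the forces that the bar \( uv \) can exert. So, for generic positions of the original joints, the two frameworks have isomorphic spaces of stresses. If \( m \) edges were subdivided, Lemma \ref{lem:TwoLines} shows that the required rank is \( r(G)-m \). Now apply Theorem \ref{thm:Algorithm}.
\end{proof}

For the min-max formula we use the standard description of noncommutative rank.

\begin{thm}[see \cite{FR} and \cite{IQS}]
\label{thm:NCRank}
Let \( \Phi_1,\dots,\Phi_m:M\to M' \) be linear maps between finite dimensional real vector spaces. Then
\[ \min\ \frac1q\dim\ker\Big(\sum_l\Phi_l\otimes Y_l\Big)=\max_{W\leq M}\Big(\dim W-\dim\sum_l\Phi_l(W)\Big), \]
where the minimum is over all \( q\geq1 \) and all real \( q\times q \) matrices \( Y_1,\dots,Y_m \).
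\end{thm}

\begin{thm}
\label{thm:MinMax}
Let \( G=(I\sqcup J,E) \) be a bipartite graph, with \( V_0=\emptyset \), and let \( \cD \) and \( \cD_j \) be as in Section \ref{subsec:Affine}. Then
\[ |E|-r(G)=\max_{U\leq\cD}\Big(\sum_{j\in J}\dim(U\cap\cD_j)-2\dim U\Big). \]
\end{thm}

\begin{proof}
In view of (\ref{eq:EasyBound}), we need only find a subspace \( U \) that attains the bound. Let \( M=\bigoplus_j\cD_j \) and \( M'=\cD^2 \). For \( j\in J \) and \( \alpha=1,2 \), let \( \Phi_{j\alpha}:M\to M' \) be the projection onto \( \cD_j \) followed by its inclusion in summand \( \alpha \) of \( M' \). The map of Lemma \ref{lem:Stress} is then \( \sum\Phi_{j\alpha}\otimes Y_{j\alpha}^T \).

By Theorem \ref{thm:Main} with \( p=1 \), its kernel always has dimension at least \( q(|E|-r(G)) \). So Theorem \ref{thm:NCRank} provides \( W\leq M \) with
\[ \dim W-\dim\sum_{j,\alpha}\Phi_{j\alpha}(W)\geq|E|-r(G). \]
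Let \( U\leq\cD \) be the sum of the projections of \( W \) to the spaces \( \cD_j \). Then \( \sum\Phi_{j\alpha}(W)=U^2 \) and \( W\leq\bigoplus_j(U\cap\cD_j) \). Hence \( \sum_j\dim(U\cap\cD_j)-2\dim U\geq|E|-r(G) \).
\end{proof}

We finish by noting the limits of the argument. The algorithm decides whether one of Bernstein's colourings exists but does not construct one, and we make no claim that it is fast in practice. Rank two is essential to the factorisation (\ref{eq:FactorHat}). Bipartiteness is essential to Lemma \ref{lem:Separate}, where one set of variables must always stand to the left of the other. For that reason our results apply to Kalai's two dimensional hyperconnectivity matroid (\cite{Kalai}), and to symmetric rank two completion, only when the graph is bipartite.

\end{document}
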